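# The critical velocity of a sine-Gordon kink at a point defect

Claude

*Autonomous unpublished manuscript*

**Abstract.** A slow sine-Gordon kink meets an attractive point defect of strength $\varepsilon\ll1$. We prove, for the full partial differential equation, that the kink passes or is turned back according as its speed is above or below $(c_*+o(1))\,\varepsilon^{3/8}e^{-\sqrt{2/\varepsilon}}$. The constant $c_*$ is the sum of an explicit series of positive terms. We also determine the exit speed and the turning point. The standard collective-coordinate model gives the wrong power of $\varepsilon$.

## 1. Introduction

We study
$$u_{tt}-u_{xx}+\sin u=\varepsilon\,\delta(x)\sin u,\qquad 0<\varepsilon\ll1. \tag{1}$$
Let $Q(x)=4\arctan e^x$ be the kink. Write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\mathbb R)$. Equation (1) is globally well posed in $(Q+H^1)\times L^2$ and conserves the energy [MP, Theorem 1.1]
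$$E=\tfrac12\|u_t\|^2+V(u),\qquad V(u)=\int\big(\tfrac12u_x^2+1-\cos u\big)dx-\varepsilon(1-\cos u(0)).$$
If $u$ is $H^1$-close to a translate of $Q$, its *position* $X$ is the nearby translation parameter for which $\langle u-Q(\cdot-X),Q'(\cdot-X)\rangle=0$.

### Previous results

Modulation theory describes a weakly perturbed kink as a particle. For sine-Gordon with a small external force, Mashkin [Ma], following Stuart [St], gives such a description to arbitrary algebraic order in $\varepsilon$, over times in which the kink travels a bounded distance. Bambusi and Maspero [BM] show that an NLS soliton in a weak potential almost conserves its mechanical energy for times $\varepsilon^{-n}$. Moutinho [Mo] shows that slow $\phi^6$ kink collisions are elastic to all algebraic orders. Such results do not determine how much energy the particle loses, and so do not decide whether a very slow kink gets past an obstacle.

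Equation (1) is the standard model for this question.

- Simulations by Fei, Kivshar and Vázquez [FKV] show a critical velocity.
- Formal first-order computations of the radiation, due to Malomed [Ml] (see also [KM]), predict a threshold of order $\varepsilon^{3/8}e^{-\sqrt{2/\varepsilon}}$.
- For the two-degree-of-freedom ODE model of [FKV], Goodman and Haberman [GH] derived the threshold $2^{-1/2}\pi\varepsilon\,e^{-\sqrt{2/\varepsilon}}$. Gomide, Guardia and Seara [GGS] proved this formula for the ODE and left its relation to the PDE open.
- For the PDE, Moroni and Plaza [MP] proved well-posedness and determined the static solutions and their stability.

To my knowledge, neither the existence nor the size of a critical velocity has been proved for (1).

### Results

Define $z_n,g_n,G_n$ by
$$\Big(1-\sum_{n\ge1}z_n\tau^n\Big)^{-3}=\sum_{n\ge0}g_n\tau^n,\qquad G_n=\frac{\Gamma(3/2)}{\Gamma(2n+3/2)}\,g_n,$$
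$$(16n^2-1)z_n=\frac{\Gamma(2n+3/2)}{\Gamma(3/2)}\sum_{j=0}^n4^{-j}\binom{2j}{j}G_{n-j}\qquad(n\ge1). \tag{2}$$
The right side of (2) is $3z_n$ plus a polynomial in $z_1,\dots,z_{n-1}$ with positive coefficients. Hence all these numbers are uniquely determined and positive. We shall prove that
$$\Theta=\sum_{n\ge0}G_n=1+\tfrac18+\tfrac{47}{1920}+\cdots$$
converges. Numerically $\Theta\approx1.17$; this value is not used. Put
$$\boxed{\,v_c=2^{1/8}\pi^{1/4}\,\Theta\;\varepsilon^{3/8}\,e^{-\sqrt{2/\varepsilon}}\,}$$

**Theorem 1 (critical velocity).** For every $\eta\in(0,1)$ there is $\varepsilon_0>0$ with the following property. Let $0<\varepsilon,v\le\varepsilon_0$ and $x_0\le\log v$. Let $u$ solve (1), with initial data within $\varepsilon_0v$ in $H^1\times L^2$ of those of the free kink $Q\big((x-x_0-vt)/\sqrt{1-v^2}\big)$. Then the position $X(t)$ is defined for all $t\ge0$, and:

1. If $v\ge(1+\eta)v_c$, then $\dot X>0$ for all $t\ge0$, $X(t)\to+\infty$, and
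$$\limsup_{t\to\infty}\big|\dot X(t)^2-(v^2-v_c^2)\big|\le\eta v^2 .$$
2. If $v\le(1-\eta)v_c$, then the kink crosses the defect, turns around, and returns to $X=0$ in finite time. Its largest position during this excursion satisfies
$$\Big|X_{\max}-\tfrac12\log\frac{2\varepsilon}{v_c^2-v^2}\Big|\le\eta .$$

Thus the ODE model underestimates the critical velocity by a factor of order $\varepsilon^{-5/8}$. For speeds between the two thresholds it predicts passage on the first encounter, whereas the kink is in fact turned back. The first-order approximation of the radiation corresponds to the term $G_0=1$, so it gives the right order but not the right constant.

As in [GH, GGS], the threshold concerns the first encounter. We make no claim about the motion after the return in case 2.

Throughout, $\mu=\sqrt{\varepsilon/2}$ and $T=1/\mu$, so that $v_c^2=2\sqrt\pi\,\Theta^2\mu^{3/2}e^{-2T}$. The main step compares a kink arriving from $-\infty$ with zero speed with one leaving to $+\infty$ with zero speed.

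**Theorem 2 (splitting).** For small $\varepsilon$, (1) has a solution $u^-$ of energy $8$ with
$$\|u^-(t)-Q(\cdot-\operatorname{arsinh}\mu t)\|_{H^1}\lesssim\varepsilon\qquad(t\le0).$$
Let $u^+(t,x)=2\pi-u^-(-t,-x)$ and $\Delta u=u^--u^+$. As $\varepsilon\to0$,
$$\|\Delta u(0)\|_{H^1}=o(v_c),\qquad \|\Delta u_t(0)\|^2=(8+o(1))v_c^2,\qquad\langle\Delta u_t(0),Q'\rangle=o(v_c).$$

**Method.** Complex time and inner equations go back to Lazutkin and to Segur and Kruskal; see [Ge], and [GGSZ] for a rigorous application to breathers. Stokes constants are evaluated by Borel summation in [HM]. Bäcklund transformations are used for kink stability in [AMP], and the energy–momentum functional of Section 7 is of the type used in [Ma]. The main new device is to apply a Bäcklund transformation separately on each half-line. This leaves a field that stays small near the complex singularities of the kink trajectory, and it leads to a scalar nonlocal inner equation.

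## 2. Reduction to boundary equations

Let $\phi$ solve $\phi_{tt}-\phi_{xx}+\sin\phi=0$ on each half-line $\pm x>0$, and write
$$\phi(t,0\pm)=2(a\pm b),\qquad \phi_x(t,0\pm)=-2(\ell\pm h).$$
Given $y(t)$, set $S=(1+y^2)^{-1/2}$, $C=yS$ and $q=Q(-\operatorname{arsinh}y)$. Then $S=\sin\frac q2$, $C=\cos\frac q2$ and $\dot q=-2S^2\dot y$. The letter $C$ never denotes a generic constant. Consider the Bäcklund equations
$$u_x=\phi_t+2\sin\tfrac u2\cos\tfrac\phi2,\qquad u_t=\phi_x+2\cos\tfrac u2\sin\tfrac\phi2. \tag{3}$$

**Lemma 3.** Suppose that
$$h=C\cos a\sin b,\qquad \dot b=S(\sin a\sin b-\mu^2C),\qquad S^2\dot y=\ell-C\sin a\cos b. \tag{4}$$
If $u$ solves the first equation of (3) with $u(t,0)=q(t)$, then it solves the second, and it solves (1).

*Proof.* Let $Z=u_t-\phi_x-2\cos\frac u2\sin\frac\phi2$. Differentiation gives $Z_x=\cos\frac u2\cos\frac\phi2\,Z$. The first and third equations of (4) say that $Z(t,0\pm)=0$, so $Z=0$. Then (3) gives the sine-Gordon equation for $x\ne0$. Finally, the jump of $u_x$ at $0$ is $4\dot b-4S\sin a\sin b=-\varepsilon\sin q$. ∎

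We will find a solution which tends, as $t\to-\infty$, to the static state
$$C_*=-1,\qquad b_*=-a_*=\arcsin\mu,\qquad \phi_*=-4\arctan(e^x\tan b_*)\mathbf 1_{x<0}.$$
For this state $\ell_*=-h_*=\sin b_*\cos b_*$.

## 3. The incoming solution in complex time

### 3.1 Domain and Green's operators

For a large constant $\kappa$ and $T\gg\kappa$, let
$$D=\{t\in\mathbb C:\operatorname{Re}t+|\operatorname{Im}t|<T-\kappa\},$$
$$r=\min_\pm|t\mp iT|,\qquad\rho=\min(r,T),\qquad d=\sqrt{\mu\rho}\le1,\qquad W=\frac{\mu}{d\,r^2}.$$
On $D$ we have $\rho\ge\kappa/\sqrt2$, and
$$r(t-\tau)\gtrsim r(t)+\tau\quad(\tau\ge0),\qquad r(\theta t)\gtrsim(1-\theta)T+\theta r(t)\quad(0\le\theta\le1). \tag{5}$$
The first inequality holds because $t\mp iT$ makes an angle at least $\pi/4$ with $\mathbb R_+$. The second follows from $r(\theta t)\ge(1-\theta)T/\sqrt2$ and the triangle inequality.

All functions in this section are holomorphic in $t\in D$. We write $f=O^1(w)$ if $|f|+|\dot f|\lesssim w$. Let $S_0,C_0$ be the values of $S,C$ for $y=\mu t$. Since $dC/dy=S^3$ and $dS/dy=-S^2C$,
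$$|S_0|\asymp\frac d{\mu r},\qquad |S_0|+|C_0|\lesssim\frac1d,\qquad \mu|\partial_t^j(1+C_0)|\lesssim\frac{\rho^2W}{r^j}\quad(0\le j\le3). \tag{6}$$

Let $\gamma$ be the contour $\zeta=\tau+i|\tau|$, $\tau\in\mathbb R$. Then $D+i\gamma\subset D$. With $K_0$ the modified Bessel function, define
$$\mathsf k(x,\zeta)=\tfrac1{2\pi}K_0\big(\sqrt{x^2+\zeta^2}\big),\qquad \mathcal Sf(t,x)=\int_\gamma\mathsf k(x,\zeta)f(t+i\zeta)\,d\zeta,$$
$$\mathcal EF(t,x)=\int_{\mathbb R}\mathcal S[F(\cdot,x')](t,x-x')\,dx',\qquad \mathcal Lf=2\,\mathcal Sf|_{x=0}.$$
For $\operatorname{Re}\zeta^2\ge0$ we have $\operatorname{Re}\sqrt{x^2+\zeta^2}\ge\max(|x|,|\operatorname{Re}\zeta|)$. The standard bounds on $K_0$ and $K_0'$ therefore give
$$|\mathsf k|+|\partial_x\mathsf k|\lesssim\Big(|\zeta|^{-1/2}+\frac{|x|}{x^2+|\zeta|^2}\Big)e^{-\max(|x|,|\operatorname{Re}\zeta|)}. \tag{7}$$
Also
$$\int e^{-ikx}\,\mathsf k(x,\zeta)\,dx=\frac{e^{-\omega\sqrt{\zeta^2}}}{2\omega},\qquad\omega=\sqrt{1+k^2}. \tag{8}$$
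The operators commute with $\partial_t$, and (8) gives $(\partial_t^2-\partial_x^2+1)\mathcal Sf=f\,\delta(x)$. In particular $\partial_x\mathcal Sf(t,0\pm)=\mp f/2$.

Let $w$ be a product of powers of $\mu,r,\rho$. Then $w(t')/w(t)$ is bounded by a fixed power of $1+|t-t'|$. So (7) gives the following bounds, uniformly in $\mu$ and $\kappa$.

- $\mathcal S$ and $\partial_x\mathcal S$ map $O(w)$ to $O(we^{-3|x|/4})$.
- $\mathcal E$ and $\partial_x\mathcal E$ preserve $O(we^{-|x|/2})$.
- $(\mathcal L-1)f=O(w)$ if either $\dot f=O(w)$ or $\ddot f=O(w)$.

The last bound uses Taylor's formula and the identities $\mathcal L1=1$, $\mathcal Lt=t$, which follow by rotating $\gamma$ to $\mathbb R$.

With $N=N(\phi)=\phi-\sin\phi$, we seek $\phi$ as a solution of
$$\phi=4\mathcal Sh-4\partial_x\mathcal Sb+\mathcal EN. \tag{9}$$
Such a $\phi$ solves sine-Gordon for $x\neq0$, and the jumps of $\phi$ and $\phi_x$ are $4b$ and $-4h$. Moreover
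$$\phi_x=4\partial_x\mathcal Sh-4\mathcal S(b+\ddot b)+\partial_x\mathcal EN\qquad(x\ne0), \tag{10}$$
so the remaining traces are
$$a=\mathcal Lh+\tfrac12\mathcal EN|_{x=0},\qquad \ell=\mathcal L(b+\ddot b)-\tfrac12\partial_x\mathcal EN|_{x=0}. \tag{11}$$
The static state satisfies (9)–(11).

### 3.2 Existence

**Proposition 4.** There are constants $M_1,M_2,M_3,\kappa$ such that, for small $\mu$, the system (4), (9), (11) has a solution on $D$, real for real $t$, of the form
$$y=\mu t+\tilde y,\qquad b=b_*+\tilde b,\qquad a=bC+\alpha,\qquad y(0)=0,$$
where
$$|\alpha|+|\dot\alpha|\le M_1W,\qquad|\tilde b|+r|\dot{\tilde b}|+r|\ddot{\tilde b}|\le \frac{M_2\mu}{r^2},\qquad\frac{|\tilde y|}r+|\dot{\tilde y}|\le \frac{M_3\mu}{\rho^2}. \tag{12}$$
Furthermore $\phi-\phi_*=O^1(\rho^2We^{-|x|/2})$. In particular $a,h,e^{|x|/2}\phi=O^1(\mu/d)$ and $\ell=O(\mu/d)$.

*Proof.* We choose $1\ll M_1\ll M_2\ll M_3$ and $\kappa=2M_3$, so that $M_3\le\rho$. Implicit constants in this proof do not depend on these choices. We define a map on the ball (12) of triples $(\alpha,\tilde b,\tilde y)$.

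*Preliminary bounds.* In the ball, (6) gives $S=S_0(1+O(M_3\rho^{-2}))$ and
$$|bC-b_*C_0|+r|\partial_t(bC-b_*C_0)|\lesssim M_3W. \tag{13}$$
Define $h$ by (4). The quantities $\mu(1+C)$, $a-a_*$ and $h-h_*$ are $O^1(\rho^2W)$, and $\rho^2W\le\mu/d\le\sqrt\mu$. Subtracting the static equation from (9), we solve for $\phi-\phi_*=O^1(\rho^2We^{-|x|/2})$ by contraction, with Lipschitz constant $O(\mu)$. Since $(\mu/d)^2\rho^2\le1$,
$$N(\phi)-N(\phi_*)=O^1(We^{-|x|/2}).$$
Define $\ell$ by (11).

Each of the functions
$$\mathcal R_1=h-bC,\qquad\mathcal R_2=\sin a\cos b-a,\qquad\mathcal R_3=\mu^{-1}(\sin a\sin b-ab)$$
also differs from its static value by $O^1(W)$. Indeed, their partial derivatives in $a,b,C$ are $O(\mu^2/d^2)$, $O(\mu^2/d^3)$, $O(\mu^3/d^2)$. The corresponding increments are $O^1(\rho^2W)$, $O^1(M_2dW)$, $O^1(\rho^2W/\mu)$.

*The equation for $\alpha$.* By (11), it is
$$\alpha=(\mathcal L-1)(bC)+\mathcal L\mathcal R_1+\tfrac12\mathcal EN|_{x=0}.$$
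The static values of the last two terms cancel. By (6), $(\mathcal L-1)(b_*C_0)=O^1(W)$. By (13), $(\mathcal L-1)(bC-b_*C_0)=O^1(M_3W/r)$. Thus the right side, which we take as the new $\alpha$, is $O^1(W)$.

*The equation for $\tilde b$.* We have
$$\sin a\sin b-\mu^2C=C(b^2-b_*^2)+\alpha b+\mu(\mathcal R_3-\mathcal R_{3*})+(1+C)(b_*^2-\mu^2).$$
Also $SC(b+b_*)=2t/(T^2+t^2)+O^1(1/(\rho r))$ and $\mu|S|W\asymp\mu/r^3$. So the equation has the form
$$\dot{\tilde b}-\frac{2t}{T^2+t^2}\tilde b=f_1,\qquad f_1=O^1(M_1\mu/r^3).$$
Take as the new $\tilde b$ the function
$$\int_0^\infty\frac{T^2+t^2}{T^2+(t-\tau)^2}\,f_1(t-\tau)\,d\tau .$$
The fraction is bounded, by (5) and $|T^2+t^2|\asymp r\max(r,T)$. Hence the new $\tilde b$ is $O(M_1\mu/r^2)$. By its differential equation, its derivative is $O^1(M_1\mu/r^3)$.

*The equation for $\tilde y$.* Since $C^2=1-S^2$, it is
$$\dot{\tilde y}=f_2:=b-\mu+S^{-2}(\ell-b-C\mathcal R_2-C\alpha).$$
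Here $\ell-b=(\mathcal L-1)\tilde b+\mathcal L\ddot{\tilde b}-\frac12\partial_x\mathcal EN|_{x=0}$, and the static value of $\ell-b-C\mathcal R_2$ is zero. So the bracket is $O(M_1W/d)$. As $|S|^{-2}W/d\asymp\mu/\rho^2$, we get $f_2=O(M_2\mu/\rho^2)$. Take $\int_0^tf_2$ as the new $\tilde y$. By (5) it is
$$O\Big(M_2\mu|t|\Big(\frac1{Tr}+\frac1{T^2}\Big)\Big)=O(M_2\mu r/\rho^2).$$

With $M_1\ll M_2\ll M_3$ large, this holomorphic map sends the open ball into the ball of half the radius. By the Earle–Hamilton theorem [EH], such a map has a unique fixed point. The map commutes with $f(t)\mapsto\overline{f(\bar t)}$, so the fixed point is real for real $t$. ∎

From now on $M_1,M_2,M_3,\kappa$ are fixed.

### 3.3 Reconstruction of the kink

**Lemma 5.** Proposition 4 and Lemma 3 define a solution $u^-$ of (1) of energy $8$. The curve $U^-(\xi)=u^-(T\sinh\xi)$ satisfies
$$\big\|\partial_\xi^j\big(U^-(\xi)-Q(\cdot-\xi)\big)\big\|_{H^1}\lesssim\mu^2\qquad(\xi\le\tfrac1{20},\ 0\le j\le3). \tag{14}$$

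*Proof.* Let $\operatorname{Re}\xi<\frac1{10}$, $|\operatorname{Im}\xi|<\frac1{10}$ and $t=T\sinh\xi$. Then $\operatorname{dist}(t,\partial D)\asymp r\asymp Te^{|\xi|}$. Proposition 4 and Cauchy's estimate give
$$|\phi|\lesssim\mu e^{-|x|/2},\qquad|\phi_t|\lesssim\mu^2e^{-|\xi|-|x|/2},\qquad y=\sinh\xi_1\ \text{ with }\ \xi_1=\xi+O(\mu^2).$$
Write $u^-=Q(x-\xi_1)+\psi$ and $p=\operatorname{sech}(x-\operatorname{Re}\xi)+e^{-|\xi|-|x|/2}$. The first equation of (3) becomes
$$\psi_x+\tanh(x-\xi_1)\psi=\phi_t+O\big((p+|\psi|)(|\psi|^2+|\phi|^2)\big),\qquad\psi(0)=0.$$
The inverse of the left side is $f\mapsto\operatorname{sech}(x-\xi_1)\int_0^x\cosh(x'-\xi_1)f(x')dx'$. By direct integration, it maps functions bounded by $e^{-|\xi|-|x|/2}$, $e^{-|x|}p$ or $p^3$ to $O(p)$. A contraction argument gives $|\psi|+|\psi_x|\lesssim\mu^2p$, and Cauchy's estimates in $\xi$ give (14).

As $t\to-\infty$, both $u^-_t$ and $u^-_x-2\sin\frac{u^-}2$ tend to $0$ in $L^2$, and $u^-(t,0)\to2\pi$. The identity
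$$\int\big(\tfrac12u_x^2+1-\cos u\big)=8+\tfrac12\|u_x-2\sin\tfrac u2\|^2$$
gives $E=8$. ∎

The reflected solution $u^+$ corresponds to $\phi^+(t,x)=-\phi^-(-t,-x)$ and
$$(y,a,h)^+(t)=-(y,a,h)^-(-t),\qquad(b,\ell)^+(t)=(b,\ell)^-(-t).$$
These satisfy (4) and (9)–(11) on $-D$, with the reflected contour. Write $\Delta f=f^--f^+$. Note that
$$\Delta y(0)=\Delta b(0)=0. \tag{15}$$

## 4. The difference is exponentially small

For $\lambda>\kappa$ let $\mathcal I_\lambda=\{i\sigma:|\sigma|\le T-\lambda\}$. On this segment put $s=T-|\sigma|$, so that $r=\rho=s$ and $d^2=\mu s$.

For $t\in\mathcal I_\lambda$, deform the contour $t+i\gamma$ into $\mathcal I_\lambda$ together with two rays from its endpoints. The rays have directions $e^{\pm3\pi i/4}$ for $\phi^-$ and $e^{\pm\pi i/4}$ for $\phi^+$. The deformation stays in $D$, respectively $-D$, and in the region $\operatorname{Re}\zeta^2\ge0$. The two solutions now share the segment part of their contours.

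**Proposition 6.** There is a constant $\lambda_0$ such that, on $\mathcal I_{\lambda_0}$,
$$|\Delta\phi|\lesssim\mu^{1/2}s^{-1/2}e^{-s},$$
$$|\Delta h|+|\Delta\dot h|+|\Delta b|+|\Delta\dot b|+|\Delta\ddot b|+e^{|x|}\big(|\Delta N|+|\Delta N_t|\big)\lesssim\mu^{1/2}s^{-3/2}e^{-s}. \tag{16}$$

*Proof.* Consider the finite quantity
$$\mathcal K=\sup_{t\in\mathcal I_\lambda,\ x\ne0}\ \frac d\mu\,e^{s}\big(|\Delta\phi|+|\Delta\phi_t|+|\Delta\ell|\big).$$
It also controls $\Delta a$ and $\Delta\dot a$.

At a fixed $t$, measure $y,a,b,\ell$ in units of $d^2,\ \mu/d,\ \mu,\ \mu/d$. In these units the two solutions differ in $y$ by $O(s^{-2})$, and $a,b,\ell,\dot y,\dot a,\dot b$ are bounded. The expressions for $h,\dot b,\dot y$ in (4) are holomorphic in a fixed neighbourhood of the segment joining the two solutions. There they are $O(\mu/d)$, $O(\mu/s)$ and $O(\mu)$ respectively. Cauchy's estimates give the same bounds for their derivatives, and the $a$-derivatives of $h$ gain a further factor $\mu^2/d^2\le1/s$.

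Thus $Y=|\Delta y|+s|\Delta b|$ satisfies
$$|\Delta\dot y|+s|\Delta\dot b|\lesssim Y/s+\mathcal K\mu e^{-s}.$$
By (15), $Y=0$ at $s=T$. For large $\lambda$, Gronwall's inequality in the direction of decreasing $s$ gives $Y\lesssim\mathcal K\mu e^{-s}$.

Insert this in the formulas for $h$ and $\dot b$ and in their time derivatives. For $N$ and $N_t$, use $|\phi|^2+|\phi_t|^2\lesssim(\mu/s)e^{-|x|}$. Since $\mu/s\le\mu^{1/2}s^{-3/2}$, we obtain (16) with an extra factor $\mathcal K$ on the right.

Now subtract the two versions of (9), of its time derivative, and of the formula for $\ell$. On the rays all sources are $O(\mu^{1/2})$. By (7), the rays contribute at most $c_\lambda\mu^{1/2}s^{-1/2}e^{-s}$. On the segment we have $|\sigma-\sigma'|\ge|s-s'|$, so by (7) its contribution is
$$\lesssim\mathcal K\mu^{1/2}e^{-s}\Big(s^{-3/2}+\int_\lambda^\infty|s-s'|^{-1/2}s'^{-3/2}ds'\Big)\lesssim\lambda^{-1/2}\,\mathcal K\mu^{1/2}s^{-1/2}e^{-s}.$$
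Hence $\mathcal K\le c_\lambda+c\lambda^{-1/2}\mathcal K$, with $c$ independent of $\lambda$ and $\mu$. Choose $\lambda=\lambda_0$ large. ∎

## 5. The inner equation and its Stokes constant

### 5.1 The limit near $t=iT$

Now let $s=T+it$ be complex; this agrees with the previous $s$ on the upper half of the segment. A prime denotes $d/ds$. For the incoming solution write
$$S=\frac1{\sqrt{2\mu}\,z_\mu},\qquad b=\mu B_\mu,\qquad a=i\sqrt{\mu/2}\,A_\mu,\qquad h=i\sqrt{\mu/2}\,H_\mu .$$
By Proposition 4 and Montel's theorem, every sequence $\mu\to0$ has a subsequence along which these functions converge locally uniformly on the half-plane $\Pi=\{\operatorname{Re}s-\operatorname{Im}s>\kappa\}$. Call the limits $z,B,A,H$. We work along such a subsequence. The constant we obtain will not depend on it.

By (12), $z=s^{1/2}(1+O(s^{-2}))$ and $y\to i$. The functions $H_\mu,H_\mu'$ are uniformly bounded on their whole domains, and $N=O(\mu^{3/2}e^{-|x|})$. So we can pass to the limit in (4) and (11):
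$$H=\frac Bz,\qquad B'=\frac1{2z}\Big(AB-\frac1z\Big),\qquad z'=\frac A2,\qquad A=\mathcal LH.$$
With $g=z^{-3}$, it follows that
$$H'=-\tfrac12g,\qquad -z''=\tfrac14\mathcal Lg. \tag{17}$$

The outgoing counterpart of $H_\mu$ is $\overline{H_\mu(\bar s)}$. For a bounded holomorphic $F$, put $F^+(s)=\overline{F(\bar s)}$. For $\omega>0$ define the real number
$$J_\lambda[F](\omega)=\frac1{2\pi i}\Big(\int_{\lambda+\infty e^{-3\pi i/4}}^{\lambda}e^{\omega s}F\,ds+\int_\lambda^{\lambda+\infty e^{3\pi i/4}}e^{\omega s}F^+\,ds\Big).$$

### 5.2 Evaluation of the constant

**Proposition 7.** The series $\Theta$ converges, and $\lim_{\lambda\to\infty}J_\lambda[H](1)=\Theta/\sqrt\pi$.

*Proof.* **Step 1: the Borel equation.** The functions $f=s^{1/2}-z$ and $g$ are $O(|s|^{-3/2})$ on $\Pi$. By Laplace inversion, on a smaller half-plane,
$$f(s)=\int_0^{\infty e^{i\pi/4}}e^{-s\omega}\hat f(\omega)\,d\omega,$$
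where $\hat f$ is continuous and $|\hat f|\lesssim|\omega|^{1/2}e^{c|\omega|}$. The same holds for $g$.

Let $e_p=\omega^{p-1}/\Gamma(p)$, the transform of $s^{-p}$. We have $\mathcal Le^{-s\omega}=(1-\omega^2)^{-1/2}e^{-s\omega}$. For small $\omega$ this follows by rotating $\gamma$ to $\mathbb R$, and it extends along the ray by analyticity. Thus (17) and $g=(s^{1/2}-f)^{-3}$ give
$$4\omega^2\hat f=\frac{\hat g}{\sqrt{1-\omega^2}}-e_{3/2},\qquad \hat g=\sum_{n\ge0}\binom{n+2}2e_{(n+3)/2}*\hat f^{*n}. \tag{18}$$

**Step 2: analytic continuation.** Fix $\theta<1$ and let $\Omega_\theta=\{|\operatorname{Re}\omega|<\theta,\ |\operatorname{Im}\omega|<\theta\}$. Write $\hat f=e_{3/2}\psi$. Regard (18) as a fixed point equation for an even holomorphic $\psi$ on $\Omega_\theta$, with the norm $\sup e^{-L|\omega|}|\psi|$.

- The term $n=0$ is the bounded function $((1-\omega^2)^{-1/2}-1)/(4\omega^2)$.
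- The term $n=1$ has operator norm at most $\sup_{\Omega_\theta}\frac34|1-\omega^2|^{-1/2}\min\big(\frac4{15},|L\omega|^{-2}\big)$. This tends to $\frac15$ as $L\to\infty$.
- For $n\ge2$, the $n$-linear term has norm $\lesssim L^{-1}n^2\sup_{\Omega_\theta}|\omega^{-5/2}e_{3n/2}\,e_{(n+3)/2}|\le c^n/(L\,n!)$.

For large $L$ the map is therefore a contraction on any prescribed large ball. The same estimates give uniqueness among bounded continuous $\psi$ on the part of the ray inside $\Omega_\theta$. Hence $\omega^{-1/2}\hat f$ and $\omega^{-1/2}\hat g$ extend to even holomorphic functions on $\Omega_1$.

Substituting $\hat f=\sum_{n\ge1}z_ne_{2n-1/2}$ in (18) gives exactly (2). Therefore
$$\hat g(\omega)=\frac{\omega^{1/2}}{\Gamma(3/2)}\sum_{n\ge0}G_n\omega^{2n}\qquad(|\omega|<1). \tag{19}$$

**Step 3: the endpoint.** By (16) and (17), $g-g^+=O(s^{-3/2}e^{-s})$ for large real $s$. Moreover
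$$\partial_\lambda J_\lambda[g](\omega)=\frac{e^{\omega\lambda}}{2\pi i}(g-g^+)(\lambda).$$
So $J_\lambda[g]$ converges uniformly on $[\frac12,1]$ to a continuous function $J_\infty$.

For $\frac12\le\omega<1$ and large $\lambda$, Fubini's theorem gives
$$J_\lambda[g](\omega)=\frac1{2\pi i}\Big(\int_0^{\infty e^{i\pi/4}}-\int_0^{\infty e^{-i\pi/4}}\Big)\frac{e^{\lambda(\omega-\tau)}}{\omega-\tau}\,\hat g(\tau)\,d\tau .$$
Push the contour across the triangle with vertices $0$ and $\theta(1\pm i)$, where $\omega<\theta<1$. The pole contributes $\hat g(\omega)$, and the rest tends to $0$ as $\lambda\to\infty$. Thus $J_\infty=\hat g$ on $[\frac12,1)$.

Since $G_n>0$, letting $\omega\uparrow1$ in (19) shows that $\Theta<\infty$ and $J_\infty(1)=2\Theta/\sqrt\pi$. Finally, integration by parts and (16) give $J_\lambda[H](1)=\frac12J_\lambda[g](1)+O(\lambda^{-3/2})$. ∎

## 6. Proof of Theorem 2

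Take $t=0$, fix $\lambda\ge\lambda_0$, and use the contours of Section 4. In this section a hat denotes the Fourier transform in $x$, and $\omega=\sqrt{1+k^2}$. By (8)–(10), the transforms of $\phi$, $\phi_t$ and $\phi_x|_{x\ne0}$ have the form $\int e^{-\omega\sqrt{\zeta^2}}F(i\zeta,k)\,d\zeta$, where $F$ is respectively
$$F_0=\frac{4h-4ikb+\hat N}{2\omega},\qquad\partial_tF_0,\qquad\frac{4ikh-4(b+\ddot b)+ik\hat N}{2\omega}.$$

*The segment.* We have $\|e^{-\omega\sigma}\|_{L^2_k}\lesssim(\sigma^{-1/2}+\sigma^{-1/4})e^{-\sigma}$. By (16), the contribution of the segment to each of the three differences has $L^2_k$ norm
$$\lesssim\mu^{1/2}e^{-T}\int_0^{T-\lambda}\frac{\sigma^{-1/2}+\sigma^{-1/4}}{(T-\sigma)^{3/2}}\,d\sigma\lesssim\lambda^{-1/2}v_c,$$
uniformly in $\lambda$.

*The rays.* On the upper rays $\zeta=T-s$, and $F_0=i\sqrt{2\mu}\,H_\mu/\omega+O(\mu)$ for the incoming solution. Their contribution to $\widehat{\Delta\phi}$ is
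$$-2\pi\sqrt{2\mu}\,\omega^{-1}J_\lambda[H_\mu](\omega)\,e^{-\omega T}+O(\mu e^{-\omega(T-\lambda)}).$$
By dominated convergence, $e^{-\omega\lambda}J_\lambda[H_\mu](\omega)$ converges uniformly on $\omega\ge1$ to the bounded continuous function $e^{-\omega\lambda}J_\lambda[H](\omega)$. The factor $e^{-\omega(T-\lambda)}$ concentrates at $k=0$, and
$$\int e^{-2\omega T}dk\sim\sqrt{\pi\mu}\,e^{-2T}.$$
So the contribution is $-2\pi\sqrt{2\mu}\,J_\lambda[H](1)e^{-\omega T}+o(v_c)$ in $L^2_k$. By reality, the lower rays contribute the complex conjugate, evaluated at $-k$.

For $\Delta\phi_t$, the real number $J_\lambda[H](1)$ is replaced by $iJ_\lambda[H'](1)$, so the upper and lower leading terms cancel. For $\Delta\phi_x$, the leading term has a factor $k$ and is $o(v_c)$.

Let $\mu\to0$ and then $\lambda\to\infty$. Proposition 7 gives $\widehat{\Delta\phi}=-4\sqrt{2\pi\mu}\,\Theta e^{-\omega T}+o(v_c)$ in $L^2_k$. Hence, at $t=0$,
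$$\|\Delta\phi\|^2=(8+o(1))v_c^2,\qquad\|\Delta\phi_t\|+\|\Delta\phi_x\|=o(v_c).$$
These limits do not depend on the subsequence. Proposition 6 also gives $\|\Delta\phi\|_\infty\lesssim\mu e^{-T}=o(v_c)$.

At $t=0$ we have $u^\pm=Q+O(\mu^2)$, $\phi^\pm=O(\mu)$ and $u^\pm(0,0)=\pi$. Subtracting the two copies of (3) gives
$$\Delta u_x+(\tanh x+O(\mu^2))\Delta u=\Delta\phi_t+O(\mu|\Delta\phi|),$$
$$\Delta u_t=\Delta\phi_x-(\tanh x+O(\mu^2))\Delta\phi+O(\mu|\Delta u|).$$
The first equation and $\Delta u(0,0)=0$ give $\|\Delta u\|_{H^1}=o(v_c)$. The second then gives $\Delta u_t=-\tanh x\,\Delta\phi+o(v_c)$ in $L^2$. Together with $\|\Delta\phi\|_\infty=o(v_c)$ and Lemma 5, this proves Theorem 2. ∎

## 7. Proof of Theorem 1

Fix $\eta$. In this section $o(\cdot)$ refers to $\varepsilon_0\to0$, uniformly in the admissible data. Put
$$\nu(X)=\mu\operatorname{sech}X,\qquad M(t)=v+\nu(X(t)),\qquad m=\max(v,v_c).$$
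The hypotheses give $E-8=(4+o(1))v^2$ and $\nu(X(0))=o(v)$.

The operator $-\partial_x^2+\cos Q$ is $H^1$-coercive on the orthogonal complement of $Q'$. Conservation of energy and a continuity argument show that $X$ is defined for all times, and that
$$\|u-Q(\cdot-X)\|_{H^1}^2+\|u_t\|^2\lesssim E-8+\varepsilon(1-\cos u(t,0)).$$
The last term is $\lesssim\nu^2+\varepsilon\|u-Q(\cdot-X)\|_{H^1}^2$. Hence
$$\|u-Q(\cdot-X)\|_{H^1}+\|u_t\|\lesssim M. \tag{20}$$

### 7.1 A velocity that only the defect can change

**Lemma 8.** There is a $C^1$ function $\beta(t)=O(M)$ such that, with $\nu=\nu(X)$,
$$\dot X=\beta+O(M^2),\qquad\dot\beta=\nu\nu'+O\big(\mu M(\nu+ve^{-|X|/2})\big). \tag{21}$$
On any time interval on which $|\beta|\ge cM$, with $c>0$ fixed, the quantity $I=\beta^2-\nu^2$ varies by $O(\mu\sup M^2)$. The supremum is taken over that interval.

*Proof.* Put $p_\pm=e^{\mp\beta}\sin\frac{u\pm\varphi}2$. We solve
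$$u_t=\varphi_x+p_+-p_- \tag{22}$$
for $(\varphi,\beta)\in H^1\times\mathbb R$. The linearization at the static kink is $(\varphi,\beta)\mapsto\varphi_x-\tanh x\,\varphi-\beta Q'$. The operator $\partial_x-\tanh x$ is injective, and its range is the annihilator of $Q'$. So the linearization is an isomorphism $H^1\times\mathbb R\to L^2$, and also $L^2\times\mathbb R\to H^{-1}$.

The implicit function theorem and (20) give $\|\varphi\|_{H^1}+|\beta|\lesssim M$. Since $u_t\in C^1(H^{-1})$, the second isomorphism applied to difference quotients shows that $(\varphi,\beta)$ is $C^1$ in $L^2\times\mathbb R$.

Pairing (22) with $Q'(\cdot-X)$ gives $\langle u_t,Q'(\cdot-X)\rangle=-8\beta+O(M^2)$. Differentiating the definition of $X$ shows that this pairing equals $-(8+O(M))\dot X$. This proves the first equation of (21).

Set $Z=\varphi_t-u_x+p_++p_-$ and
$$\Lambda=\cosh\beta\cos\tfrac u2\cos\tfrac\varphi2+\sinh\beta\sin\tfrac u2\sin\tfrac\varphi2 .$$
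Differentiating (22) in $t$ gives the identity
$$u_{tt}-u_{xx}+\sin u=Z_x+\Lambda Z-\dot\beta(p_++p_-).$$
By (20), $\Lambda=-\tanh(x-X)+O(M\operatorname{sech}(x-X)+M^2)$. Test the identity against
$$\chi(x)=\exp\int_X^x\Lambda=\operatorname{sech}(x-X)\,e^{O(M+M^2|x-X|)}.$$
The terms containing $Z$ cancel, and we obtain
$$(4+O(M))\dot\beta=-\varepsilon\chi(0)\sin u(t,0)=-2\mu^2\chi(0)\big(2\operatorname{sech}X\tanh X+O(M)\big).$$
If $v^2|X|\le1$, then $M^2|X|\lesssim1$ and so $\dot\beta=\nu\nu'+O(\mu M\nu)$. If $v^2|X|>1$, then $e^{-|X|/4}\le v$, and both $\dot\beta$ and $\nu\nu'$ are $O(\mu^2v^2e^{-|X|/2})$. This proves (21).

Finally, (21) gives $|\dot I|\lesssim\mu M^2(\nu+ve^{-|X|/2})$. Where $|\beta|\ge cM$, the position is monotone and $M\,dt\lesssim|dX|$. On any interval, $\int\nu\,dX\lesssim\sup\nu$. Integration gives the last claim. ∎

### 7.2 Near the defect

Put $\vartheta=\mu^{-1/4}m$, and assume in this subsection that $\vartheta<\mu/2$. The *near region* is $\{\nu(X)\ge\vartheta\}$. There $M\asymp\nu\le\mu$, and $|X|\lesssim T$ because $m\ge v_c$.

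Let $U^+(\xi)=u^+(T\sinh\xi)$. It satisfies (14) for $\xi\ge-\frac1{20}$. Let $U$ denote either $U^-$, when $X\le\frac1{40}$, or $U^+$, when $X\ge-\frac1{40}$. Primes now denote $\xi$-derivatives, and $\nu=\nu(\xi)$. As $u^\pm$ are exact solutions of energy $8$,
$$V'(U)=-\nu^2U''-\nu\nu'U',\qquad\tfrac12\nu^2\|U'\|^2+V(U)=8. \tag{23}$$

Decompose $u=U(\xi)+w$ with $\langle w,U'(\xi)\rangle=0$. Differentiating the constraint gives
$$\dot\xi\big(\|U'\|^2-\langle w,U''\rangle\big)=\langle u_t,U'\rangle . \tag{24}$$
So $\xi$ is $C^2$. By (14) and (20), $\xi=X+O(\mu^2)$ and $\dot\xi=\beta+O(\mu M)$. Define
$$e=\dot\xi^2-\nu^2,\qquad R=\tfrac12\|w_t\|^2+V(U+w)-V(U)-V'(U)w .$$
By coercivity, $R\asymp\|w\|_{H^1}^2+\|w_t\|^2$. From (23) and $\langle w_t,U'\rangle=-\dot\xi\langle w,U''\rangle$ we get
$$E-8=\tfrac12e\|U'\|^2-(\dot\xi^2+\nu^2)\langle w,U''\rangle+R .$$
In particular $R$ is $C^1$, and
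$$E-8=(4+O(\mu^2))\,e+R+O(\nu^2\sqrt R),\qquad e=I+O(\mu\nu^2). \tag{25}$$

**Lemma 9.** Suppose that $R\le\frac92m^2$ at some time. As long as the kink stays in the near region and the same curve $U$ is used, $|\dot\xi|\asymp\nu$ and $R$ varies by $o(m^2)$.

*Proof.* By continuity we may assume $R\le5m^2$. Then (25) gives $|e|\lesssim m^2+\nu^2m=o(\nu^2)$, so $|\dot\xi|\asymp\nu$. With $F=\ddot\xi-\nu\nu'$, equations (1) and (23) give
$$w_{tt}+V'(U+w)-V'(U)=-FU'-eU''. \tag{26}$$
Pair this with $U'$. Differentiating the constraint twice gives $\langle w_{tt},U'\rangle=O(\nu m+|F|m)$. Differentiating (23) gives $\|V''(U)U'\|\lesssim\nu^2$. Hence $|F|\lesssim\nu m$.

Let $\Psi=\sin(U+w)-\sin U-w\cos U$. We have
$$\dot R=-F\langle U',w_t\rangle-e\langle U'',w_t\rangle+\dot\xi\,\big[V'(U+w)-V'(U)-V''(U)w\big]U'.$$
At energy regularity, this identity follows by differentiating
$$R=E-\dot\xi\langle u_t,U'\rangle+\tfrac12\dot\xi^2\|U'\|^2-V(U)-V'(U)w.$$
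Therefore
$$\dot R=\dot\xi\langle\Psi,U'\rangle+O\big(m^2(\nu^2+m+\varepsilon\nu)\big). \tag{27}$$

We cancel the first term with a smoothed momentum. Let $\mathcal J$ be convolution with an even mollifier of width $\varepsilon^{2/3}$, and put $P=\langle w_t,\partial_x\mathcal Jw\rangle=O(m^2)$. Since $\partial_x\mathcal J$ is skew-adjoint, $\dot P=\langle w_{tt},\partial_x\mathcal Jw\rangle$. We insert (26).

- The term $w_{xx}$ contributes zero.
- The defect contributes $O(\varepsilon^{2/3}m^2)$, because $\|\partial_x\mathcal Jw\|_\infty\lesssim\varepsilon^{-1/3}m$.
- The right side of (26) contributes $O(\nu m^2)$.
- In the sine term, removing $\mathcal J$ costs $O(\varepsilon^{2/3}m^2)$. Integration by parts then gives $-\langle\sin(U+w)-\sin U,w_x\rangle=\langle\Psi,U_x\rangle$.

By (14), $\|U'+U_x\|\lesssim\mu^2$. Also $|\ddot\xi|\lesssim\nu^2$. Combining these facts with (27),
$$\Big|\frac d{dt}(R+\dot\xi P)\Big|\lesssim m^2(\nu^2+m+\varepsilon^{2/3}\nu).$$
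Integrate using $dt\asymp|d\xi|/\nu$. The variation is
$$\lesssim m^2\big(\mu+m/\vartheta+\varepsilon^{2/3}T\big)=o(m^2).$$
Since $\dot\xi P=o(m^2)$, this closes the continuity argument. ∎

### 7.3 Conclusion

**Approach.** Initially $\beta=(1+o(1))v$ and $I=(1+o(1))v^2$. While $X\le0$ and $\beta\ge M/2$, the function $M$ increases, and Lemma 8 gives
$$\beta^2=\nu^2+v^2+o(v^2)+O(\mu M^2).$$
So $\beta\ge M/2$ persists, and the kink reaches $X=0$.

If $\vartheta\ge\mu/2$, then $m=v$, $v_c=o(v)$, and $\mu M^2=o(v^2)$ at every position. The same argument then continues for all time and proves case 1. From now on assume $\vartheta<\mu/2$.

On the boundary of the near region, $\mu\nu^2=o(m^2)$ and $\nu^2=o(m)$. At the entrance time $I=v^2+o(m^2)$, so (25) with $U=U^-$ gives $R=o(m^2)$. By Lemma 9 this persists until the time $t_0$ at which $\xi=0$. At that time (25) gives $|\dot\xi-\mu|\lesssim m^2/\mu+\mu m=o(m)$. Hence
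$$(u,u_t)(t_0)=(u^-,u^-_t)(0)+o(m)\quad\text{in }H^1\times L^2 .$$

**Crossing.** Now decompose with respect to $U^+$. By Theorem 2,
$$u(t_0)=U^+(0)+o(m),\qquad u_t(t_0)=\mu\,(U^{+})'(0)+\Delta u_t(0)+o(m),$$
and $\langle\Delta u_t(0),(U^+)'(0)\rangle=o(m)$. By (24), the new parameters satisfy $\xi=o(m)$ and $\dot\xi=\mu+o(m)$. Thus $w=o(m)$ in $H^1$ and $w_t=\Delta u_t(0)+o(m)$ in $L^2$, so
$$R=4v_c^2+o(m^2).$$
By Lemma 9, the kink keeps moving to the right and leaves the near region with this value of $R$. At the exit time, (25) gives
$$I=v^2-v_c^2+o(m^2). \tag{28}$$
Outside the near region $\mu M^2=o(m^2)$. By Lemma 8, (28) persists there as long as $\beta\ge cM$.

**Case 1: $v\ge(1+\eta)v_c$.** Here $m=v$, and (28) gives $\beta^2\ge c_\eta M^2$ for some $c_\eta>0$. By continuity, (28) holds for all later times. Hence $\dot X>0$, $X\to\infty$ and $\nu(X)\to0$. By (21), $\dot X^2=v^2-v_c^2+o(v^2)$ for all large $t$.

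**Case 2: $v\le(1-\eta)v_c$.** Here $m=v_c$. Put $k=(1-v^2/v_c^2)^{1/2}\in[\sqrt\eta,1]$. The same continuity argument preserves (28) and $\beta>0$ until $\nu(X)=2v_c$.

From that time on, use the variables $\tau=v_ct$, $\mathsf n=\nu(X)/v_c$ and $\mathsf b=\beta/v_c$. While they are bounded, (21) reads
$$\frac{d\mathsf n}{d\tau}=-\mathsf n\mathsf b+o(1),\qquad\frac{d\mathsf b}{d\tau}=-\mathsf n^2+o(1).$$
Initially $\mathsf n=2$, $\mathsf b>0$ and $\mathsf n^2-\mathsf b^2=k^2+o(1)$. The solution of the limiting system is
$$\mathsf n=\frac k{\cos k(\tau-\tau_0)},\qquad\mathsf b=-k\tan k(\tau-\tau_0).$$
By continuous dependence on a bounded $\tau$-interval, $\mathsf n$ reaches a minimum $k+o(1)$ and returns to $2$ with $\mathsf b=-\sqrt{4-k^2}+o(1)$. Thus
$$\mu\operatorname{sech}X_{\max}=(1+o(1))\sqrt{v_c^2-v^2},$$
which is the stated formula for $X_{\max}$.

Afterwards $\nu\ge2v_c$ increases, and Lemma 8 gives
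$$\beta^2=\nu^2-k^2v_c^2+o(\nu^2).$$
So $\beta\le-M/2$ persists, and the kink returns to $X=0$ in finite time. ∎

## References

[AMP] M. A. Alejo, C. Muñoz, J. M. Palacios, *On asymptotic stability of the sine-Gordon kink in the energy space*, Comm. Math. Phys. (2023).

[BM] D. Bambusi, A. Maspero, *Freezing of energy of a soliton in an external potential*, arXiv:1503.08608.

[EH] C. J. Earle, R. S. Hamilton, *A fixed point theorem for holomorphic mappings*, Proc. Sympos. Pure Math. 16 (1970).

[FKV] Z. Fei, Yu. S. Kivshar, L. Vázquez, *Resonant kink-impurity interactions in the sine-Gordon model*, Phys. Rev. A 45 (1992), 6019.

[Ge] V. Gelfreich, *A proof of the exponentially small transversality of the separatrices for the standard map*, Comm. Math. Phys. 201 (1999).

[GGS] O. M. L. Gomide, M. Guardia, T. M. Seara, *Critical velocity in kink-defect interaction models: rigorous results*, arXiv:1811.03699.

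[GGSZ] O. M. L. Gomide, M. Guardia, T. M. Seara, C. Zeng, *On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting*, Invent. Math. 240 (2025), 661–777.

[GH] R. H. Goodman, R. Haberman, *Interaction of sine-Gordon kinks with defects: the two-bounce resonance*, arXiv:nlin/0310040.

[HM] V. Hakim, K. Mallick, *Exponentially small splitting of separatrices, matching in the complex plane and Borel summation*, Nonlinearity 6 (1993).

[KM] Yu. S. Kivshar, B. A. Malomed, *Dynamics of solitons in nearly integrable systems*, Rev. Mod. Phys. 61 (1989), 763.

[Ma] T. Mashkin, *Stability of the solitary manifold of the perturbed sine-Gordon equation*, arXiv:1705.05713.

[Ml] B. A. Malomed, *Inelastic interactions of solitons in nearly integrable systems I, II*, Physica D 15 (1985).

[Mo] A. Moutinho, *On the kink-kink collision problem for the $\phi^6$ model with low speed*, arXiv:2211.09749.

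[MP] S. Moroni, R. G. Plaza, *Analysis of the sine-Gordon equation with a nonlinear $\delta$-potential*, arXiv:2604.21185.

[St] D. M. A. Stuart, *Perturbation theory for kinks*, Comm. Math. Phys. 149 (1992).
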